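# Quantization of quasi-Lie bialgebroids and Xu's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasi-Lie bialgebroid over a smooth base can be quantized, compatibly with twists. Over a point this is the quantization theorem for quasi-Lie bialgebras. When the trivector vanishes, the quantization is a quantum groupoid in the sense of Xu. Thus every Lie bialgebroid can be quantized, as Xu conjectured.

## 1. Results

### 1.1 Previous work

Etingof and Kazhdan [EK] quantized Lie bialgebras. Enriquez and Halbout [EH] quantized Drinfeld's quasi-Lie bialgebras [Dr], compatibly with twists. Sakáloš and Ševera [SS] then gave a direct construction of a quantization of quasi-Lie bialgebras.

In these theorems the base is a point. Xu [Xu] conjectured that every Lie bialgebroid over a manifold is the classical limit of a quantum groupoid. This statement contains both the Etingof–Kazhdan theorem and Kontsevich's quantization of Poisson manifolds [Ko]. Xu proved the regular triangular case, and Calaque [Ca] proved the triangular case. To my knowledge the general case has remained open. Morand [Mo] found a potential obstruction to *universal* quantizations of Lie bialgebroids, and conjectured that quasi-Lie bialgebroids can be quantized.

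Safronov [Sa] relates quasi-Lie bialgebroids to 1-shifted Poisson structures, and such structures on derived Artin stacks give monoidal deformations of derived categories [CPTVV]. This does not provide the deformed base algebra or the bialgebroid required by Xu's conjecture.

We extend the theorem of [EH, SS] to an arbitrary smooth base, in a form that includes Xu's conjecture.

### 1.2 Classical objects

Let $k$ be a field of characteristic zero. Let $R$ be a smooth finitely generated commutative $k$-algebra, or the algebra of smooth functions on a manifold (with $k=\mathbb R$). Let $L$ be a Lie–Rinehart algebra over $R$ with anchor $\rho$, projective of any rank as an $R$-module. The sections of a Lie algebroid are an example.

Write $U$ for the enveloping algebra of $L$ and $G=\Lambda_RL$ for its Gerstenhaber algebra. A **quasi-Lie bialgebroid** structure [Ro, ILX] consists of a degree one derivation $\delta$ of the product and the bracket of $G$, and an element $\varphi\in\Lambda^3_RL$, such that
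$$\delta^2=-[\varphi,\,\cdot\,],\qquad \delta\varphi=0.$$
It is a **Lie bialgebroid** if $\varphi=0$. Its **twist** by $\lambda\in\Lambda_R^2L$ is
$$\delta'=\delta-[\lambda,\,\cdot\,],\qquad \varphi'=\varphi+\delta\lambda-\tfrac12[\lambda,\lambda].$$

Tensor powers $U^{\otimes_Rn}$ use left multiplication by $R$. Put $\operatorname{Alt}=\sum_{p\in S_n}\operatorname{sgn}(p)\,p$, and identify $X_1\wedge\dots\wedge X_n$ with $\operatorname{Alt}(X_1\otimes\dots\otimes X_n)$. For $R=k$ these are Drinfeld's conventions.

### 1.3 Quantum objects

Put $K=k[[\hbar]]$ and $M_0=M/\hbar M$. A graded $K$-module is *topologically free* if each homogeneous component has the form $V[[\hbar]]$. Sums and tensor products of $K$-modules are $\hbar$-adically completed in each degree.

The base of a quasi-Lie bialgebroid need not be Poisson, so its quantization need not be associative. We therefore phrase the definition in terms of modules.

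Let $H$ be a topologically free $K$-algebra with $H_0=U$. Let $\mathcal M(H)$ be the category of topologically free left $H$-modules $M$ such that $M_0$ is $R$-projective. It contains $H$ by the PBW theorem.

**Definition.** A **quasi-quantum groupoid** consists of such an $H$, a $K$-bilinear monoidal structure $(\boxtimes,I,\mathsf a)$ on $\mathcal M(H)$, natural $K$-bilinear maps $j:M\times N\to M\boxtimes N$, and an element $e\in I$. Suppressing unit constraints, we require:

* **(Q1)** $I_0=R$ as a $U$-module, $e$ reduces to $1$, and $j$ induces isomorphisms of $U$-modules $M_0\otimes_RN_0\cong(M\boxtimes N)_0$.
* **(Q2)** $j(e,m)=m=j(m,e)$.
* **(Q3)** The element $\Psi=\mathsf a\, j(j(1,1),1)-j(1,j(1,1))$ of $H\boxtimes(H\boxtimes H)$ is divisible by $\hbar^2$.

It is **strict** if $\Psi=0$. For $a\in I$ and $x\in H$ put
$$\alpha(a)=j(a,1)\in H,\qquad \beta(a)=j(1,a)\in H,\qquad \Delta(x)=x\,j(1,1).$$
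It **quantizes** $(L,\delta,\varphi)$ if, for lifts $\tilde a\in I$ of $a\in R$ and $\tilde X\in H$ of $X\in L$, the following hold modulo $\hbar$:
$$\frac{\alpha(\tilde a)-\beta(\tilde a)}{\hbar}=\delta a,\qquad
\operatorname{Alt}\frac{\Delta\tilde X-j(\tilde X,1)-j(1,\tilde X)}{\hbar}=\delta X,\qquad
\operatorname{Alt}\frac{\Psi}{\hbar^2}=\varphi. \tag{1}$$

The choice of lifts is irrelevant, because $\alpha\equiv\beta$ modulo $\hbar$ and $U$ is cocommutative. The definition specializes to the two established notions.

**Proposition 1.** (a) A strict quasi-quantum groupoid is a quantum groupoid in the sense of [Xu]: a topological bialgebroid, with anchor, deforming the bialgebroid $U$ over $R$.

(b) For $R=k$, a quasi-quantum groupoid is a quasi-Hopf quantized enveloping algebra with associator $\Phi=1+\Psi$.

*Proof.* (a) This is the usual reconstruction argument [Sch]. Every $m\in M$ is the image of $1$ under a morphism $H\to M$. So $\Psi=0$ gives $\mathsf a\,j(j(m,n),p)=j(m,j(n,p))$ for all $m,n,p$. Thus $I$ is an algebra with unit $e$, and each $M$ is an $I$-bimodule through $\alpha$ and $\beta$.

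The map $j$ induces a bimodule map $M\otimes_IN\to M\boxtimes N$. This is an isomorphism, since it is one modulo $\hbar$, its source is complete, and its target is topologically free. Under it, the associativity and unit constraints become the usual ones.

Naturality gives $x(m\otimes n)=\Delta(x)(m\otimes n)$. Hence $\Delta$ is a bimodule map and
$$\Delta(x)(\beta(a)\otimes1-1\otimes\alpha(a))=0,\qquad \Delta(xy)=\Delta(x)\Delta(y).$$
Coassociativity expresses the $H$-linearity of $\mathsf a$. The $H$-linearity of the unit constraints gives Xu's anchor identities
$$x\alpha(a)=\alpha(x_{(1)}a)x_{(2)},\qquad x\beta(a)=\beta(x_{(2)}a)x_{(1)}.$$
Taking $a=e$ shows that $\varepsilon(x)=xe$ is a counit. By (Q1), all this reduces to the standard structure on $U$.

(b) Now $I=Ke$, and $j:M\otimes N\to M\boxtimes N$ is an isomorphism. By naturality, $H$ acts on $M\otimes N$ through $\Delta$, and $\mathsf a$ acts by $1+\Psi$. The axioms of a monoidal category, together with (Q2), are then Drinfeld's axioms. ∎

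In case (a), the first two formulas of (1) are Xu's classical limit. (The overall sign of $\delta$ is a convention, reversed by $\hbar\mapsto-\hbar$.) In case (b), the last two are Drinfeld's classical limit.

### 1.4 The theorem

**Theorem.** Let $(L,\delta,\varphi)$ be a quasi-Lie bialgebroid over $R$.

1. There is a quasi-quantum groupoid $H$ quantizing it.
2. If $\varphi=0$, then $H$ can be taken strict. Its base algebra is $R[[\hbar]]$ with a bidifferential star product.
3. Let $H'$ be the quantization constructed for the twist by $\lambda$. There is an algebra isomorphism $H\cong H'$, equal to the identity modulo $\hbar$, which induces a monoidal equivalence $\mathcal M(H)\simeq\mathcal M(H')$. Under this equivalence, $j'\equiv j$ and $\operatorname{Alt}\big((j'(1,1)-j(1,1))/\hbar\big)\equiv\lambda$ modulo $\hbar$.

**Corollary (Xu's conjecture).** Every Lie bialgebroid over a smooth manifold is the classical limit of a quantum groupoid.

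The case $R=k$ of part 1 is the existence theorem of [EH, SS], including infinite-dimensional quasi-Lie bialgebras.

The proof turns $G$ into a curved dg bialgebra acting on a resolution of the deformed base. From this action we form a curved dg bialgebroid. Modulo $\hbar$ its cohomology is $\operatorname{Tor}^{G}(R,R)=S_RL$, which lies entirely in total degree zero. This vanishing gives flatness and lets us remove the curvature.

Using formality of the little discs to quantize Lie bialgebras is an idea of Tamarkin [Ta2]. The bialgebroid associated with a module algebra comes from Connes and Moscovici [CM].

## 2. Tools

### 2.1 Braces

Let $\mathsf{Br}$ be the braces operad of [KS, DW]. As a graded operad it is generated by braces $x\{y_1,\dots,y_n\}$ and operations $m_n$, $n\ge2$.

For a $\mathsf{Br}$-algebra $P$, the tensor coalgebra $T^c(P[1])$ is a dg bialgebra [GJ]. We write its words as $\langle x_1|\dots|x_n\rangle$. Its differential $d$ has Taylor components $m_1,m_2,\dots$, where $m_1$ is the differential of $P$. Its product is
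$$\langle x_1|\dots|x_p\rangle\langle y_1|\dots|y_q\rangle
=\sum\pm\langle y_1|\dots|x_1\{y_i,\dots\}|\dots|x_p\{y_l,\dots\}|\dots|y_q\rangle. \tag{2}$$
The $y$'s stay in order, and braces may be empty. Signs follow the Koszul rule in $P[1]$.

The bracket of $P$ is the commutator of one-letter words. Its product is defined by $m_2\langle x|y\rangle=(-1)^{|x|}\langle xy\rangle$. These make $H^\bullet(P)$ a Gerstenhaber algebra.

Let $\mathcal D$ be the $\mathsf{Br}$-algebra of normalized polydifferential Hochschild cochains of $R$, graded by arity. Braces are insertions, and $d=[\langle\mu_0\rangle,\cdot\,]$, where $\mu_0\langle a|a'\rangle=\langle aa'\rangle$. Its cohomology is the Gerstenhaber algebra $T=\Lambda_R\operatorname{Der}R$.

For any $\gamma\in\hbar P^2[[\hbar]]$, put
$$d^\gamma=d+[\langle\gamma\rangle,\cdot\,],\qquad \omega=m_1\gamma+\tfrac12[\gamma,\gamma].$$
Then $d^\gamma$ is a derivation and a coderivation, and
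$$(d^\gamma)^2=[\langle\omega\rangle,\cdot\,],\qquad d^\gamma\langle\omega\rangle=0. \tag{3}$$
Its components are $m_1^\gamma=m_1+[\gamma,\cdot\,]$ and $m_n^\gamma=m_n+\gamma\{\cdots\}$ for $n\geq 2$. The original braces and the $m_n^\gamma$, $n\ge2$, define the *twisted action* of the graded operad $\mathsf{Br}$.

### 2.2 Formality

For a graded space $V$, let $\mathsf S(V)=S^c(\operatorname{coLie}(V[1])[1])$ be the cofree Gerstenhaber coalgebra with counit. Write $\overline{\mathsf S}(V)$ for the kernel of the counit and $\operatorname{pr}$ for the projection to the cogenerators $V[2]$. Exponentials and the symbol $\odot$ refer to the symmetric product.

A $\mathsf{Ger}_\infty$-structure on $V$ is a square-zero coderivation $Q$ of degree one with $Q(1)=0$. An $\infty$-morphism is a morphism of these coaugmented dg coalgebras. We use three published results.

**(F1)** *There is a quasi-isomorphism of operads $\kappa:\mathsf{Ger}_\infty\to\mathsf{Br}$ which induces the above Gerstenhaber structure on cohomology, restricts to the above dg Lie structure, and is compatible with twisting.*

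Existence of a quasi-isomorphism follows from [KS, Ta1], and compatibility with twisting is [DW, Theorem 1.1]. Explicitly, let $Q_P$ be the structure induced by $\kappa$ on a $\mathsf{Br}$-algebra $P$. Then the components of $y\mapsto\operatorname{pr}Q_P(e^\gamma y)$ of arity at least two are the operations that $\kappa$ induces from the twisted action. This is an identity in the graded operad $\operatorname{Tw}\mathsf{Br}$, so it does not require $\omega=0$. The components of arity zero and one are $\omega$ and $m_1^\gamma$.

**(F2)** *There is a $\mathsf{Ger}_\infty$-morphism $F:T\rightsquigarrow\kappa^*\mathcal D$ inducing the identity on cohomology* [DTT, §§3–4].

The choice of $\kappa$ plays no role in [DTT]. For manifolds the theorem is stated there for sheaves. It passes to global sections because the sheaves of polyvector fields and polydifferential operators are fine. The induced map can be made the identity by composing with an automorphism of $T$.

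**(F3)** For a Gerstenhaber algebra $V$, let $\Omega V$ be the cobar construction of $\overline{\mathsf S}(V)$ with respect to $\kappa$. As a graded $\mathsf{Br}$-algebra it is free on $\overline{\mathsf S}(V)[-2]$. *The inclusion of generators is the corestriction of an $\infty$-quasi-isomorphism $\iota:V\rightsquigarrow\kappa^*\Omega V$. Every $\infty$-morphism $V\rightsquigarrow\kappa^*P$ is the composite of $\iota$ with a strict $\mathsf{Br}$-morphism $\Omega V\to P$.*

This is operadic bar–cobar duality [LV, Chapters 6 and 11]. The quasi-isomorphism statement follows by filtering by the number of letters from $V$, since the twisted composite $\mathsf{Br}\circ_\kappa\mathsf{Ger}^\vee$ is acyclic in arities at least two.

### 2.3 A lifting lemma

**Lemma 2.** Let $M$ be a topologically free complex such that $H^\bullet(M_0)$ is concentrated in degree zero. Then $M$ is the direct sum of $H^0(M_0)[[\hbar]]$ and a contractible complex. In particular, cocycles modulo $\hbar^n$ lift to cocycles. Both $H^0(M)$ and the truncation $\tau_{\le0}M$ are topologically free, and their formation commutes with reduction modulo $\hbar^n$.

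*Proof.* Choose a contraction of $M_0$ onto its cohomology and apply the homological perturbation lemma. The series converge $\hbar$-adically. The transferred differential vanishes for degree reasons. ∎

## 3. A curved bialgebra

We first make $\delta$ inner. Let $\tilde G=G[\xi]$, with $\xi$ of degree two, and extend the bracket as a biderivation by
$$[\xi,x]=\delta x\quad(x\in G),\qquad \tfrac12[\xi,\xi]=-\varphi.$$
The Jacobi identities with one, two and three copies of $\xi$ are the axioms of a quasi-Lie bialgebroid. So $\tilde G$ is a Gerstenhaber algebra.

The map $\rho:G\to T$ extends to $\tilde G$. Indeed, applying $\delta$ to $[a,a']=0$ shows that the biderivation $\rho(\delta a)(a')$ of $R$ is skew. So there is a unique $\pi\in T^2$ with $[\pi,a]=\rho(\delta a)$.

The map $E(x)=\rho(\delta x)-[\pi,\rho x]$ vanishes on $R$ and satisfies $[E(x),a]=E([x,a])$. A polyvector of positive degree commuting with all functions is zero. Induction on degree therefore gives $E=0$. It follows that $\frac12[\pi,\pi]+\rho\varphi$ commutes with all functions, so it vanishes too. Thus $\xi\mapsto\pi$ defines a Gerstenhaber morphism $\tilde\rho:\tilde G\to T$.

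Put $P=\Omega\tilde G$, and let $f:P\to\mathcal D$ be the $\mathsf{Br}$-morphism corresponding to $F\tilde\rho$. Regarding elements of $\overline{\mathsf S}(\tilde G)$ as generators of $P$, define
$$\gamma=e^{\hbar\xi}-1\in\hbar P^2[[\hbar]],\qquad
g:\overline{\mathsf S}(G)[[\hbar]]\to P[[\hbar]],\quad g(y)=e^{\hbar\xi}y .$$
Let $C\subset P[[\hbar]]$ be the closed subalgebra generated by the image of $g$ under the $\gamma$-twisted action. Put $\mu=\mu_0+f(\gamma)$, and let $\omega$ be as in §2.1.

**Proposition 3.**

(a) $C$ is a topologically free direct summand of $P[[\hbar]]$, stable under $m_1^\gamma$, and $C_0=\Omega G$.

(b) The restriction of $g$ to $G$ induces a Gerstenhaber isomorphism $G\cong H^\bullet(C_0)$. Modulo $\hbar$, we have $fg(a)=a$ for $a\in R$ and $fg(X)=\rho(X)$ for $X\in L$.

(c) We have
$$\omega=-\hbar^2g(\varphi),\qquad m_1^\gamma g(x)\equiv\hbar\, g(\delta x)\pmod{\hbar^2}\quad(x\in G). \tag{4}$$

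*Proof.* Using the twisted action, extend $g$ to the completed free graded $\mathsf{Br}$-algebra on $\overline{\mathsf S}(G)[-2]$. Modulo $\hbar$ this map is the inclusion $\Omega G\subset\Omega\tilde G$. Hence it is a split injection of $K$-modules, with image $C$. With (F2) and (F3), this proves (a) and (b), except for stability under $m_1^\gamma$.

Let $Q$ be the coderivation of $\tilde G$. It has only binary components, so
$$Q^\xi:=e^{-\hbar\xi}Qe^{\hbar\xi}=Q+\hbar\delta-\hbar^2\varphi\odot(\cdot).$$
Here $\delta$ denotes the coderivation induced by $[\xi,\cdot\,]$. In particular $Q^\xi$ preserves $\mathsf S(G)[[\hbar]]$.

Multiplication by the exponential of a degree zero cogenerator is an automorphism of Gerstenhaber coalgebras. Also $\iota(e^{\hbar\xi})=e^\gamma$, since this element is grouplike, has zero cobracket, and projects to $\gamma$. Therefore $\iota^\xi=e^{-\gamma}\iota\, e^{\hbar\xi}$ is a morphism of coaugmented coalgebras, with corestriction $g$ on $\overline{\mathsf S}(G)$. Projecting the identity $Q_P\iota=\iota Q$ gives
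$$\operatorname{pr}Q_P\big(e^\gamma\iota^\xi(y)\big)=g(Q^\xi y),\qquad y\in\mathsf S(G). \tag{5}$$
Taking $y=1$ and $y=x\in G$ gives (4). In particular $\omega\in C$.

Let $y\in\overline{\mathsf S}(G)$. By (F1), the left side of (5) is $m_1^\gamma g(y)$ plus twisted operations applied to elements of the image of $g$. So $m_1^\gamma g(y)\in C$.

Finally we induct on the number of operations. The derivation property of $d^\gamma$ expresses $m_1^\gamma(x\{y_1,\dots,y_n\})$ through twisted operations on $x$, the $y_i$, and their images under $m_1^\gamma$. Equation (3) does the same for $m_1^\gamma m_n^\gamma(x_1,\dots,x_n)$, with the extra term $\omega\{x_1,\dots,x_n\}\in C$. Hence $m_1^\gamma C\subset C$. ∎

Thus $\mathcal B=T^c(C[1])$ is a bialgebra stable under $d^\gamma$. From now on we drop the superscript $\gamma$ and write $\omega$ also for the primitive element $\langle\omega\rangle$. Applying $f$ letter by letter, we have
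$$d^2=[\omega,\cdot\,],\qquad d\omega=0,\qquad fd=[\langle\mu\rangle,\cdot\,]f,\qquad f(\omega)=\langle\mu\rangle^2. \tag{6}$$

A *curved module* over $\mathcal B$ is a topologically free graded module with a degree one operator $d$ that satisfies the Leibniz rule and $d^2m=\omega m$. Since $\omega$ is primitive, curved modules form a monoidal category.

## 4. A curved bialgebroid

### 4.1 The base

Consider the bialgebra (2) of all Hochschild cochains of $R$. The words containing a letter of positive arity span a left ideal that is also a coideal. The quotient is $T^c(R[1])$.

Consequently $W=T^c(R[1])[[\hbar]]$ is a $\mathcal B$-module coalgebra through $f$. A word of cochains acts by applying its letters, in order, to disjoint blocks of consecutive letters. A cochain of arity zero is inserted as a new letter. By (6), the operator $dw=\langle\mu\rangle w$ makes $W$ a coalgebra in curved modules.

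Take its unreduced cobar construction. This is the free algebra on symbols $\sigma(w)$, linear in $w\in W$ and of degree $|w|+1$, with
$$z\,\sigma(w)=(-1)^{|z|}\sigma(zw)\quad(z\in\mathcal B),$$
$$d\sigma(w)=-\sigma(dw)-\sum_{w=w'w''}(-1)^{|w'|}\sigma(w')\sigma(w'').$$
Empty words are allowed. The quadratic part of $d$ squares to zero, is $\mathcal B$-linear, and anticommutes with the linear part. So this is an algebra in curved modules.

Put $\theta=\sigma\langle\,\rangle$. Since $\mu$ and $f(\omega)$ have positive arity,
$$d\theta+\theta^2=0,\qquad \omega\theta=0.$$
The derivation $\partial=d+[\theta,\cdot\,]$ satisfies $\partial\theta=\theta^2$. For nonempty $w$, the element $\partial\sigma(w)$ is given by the formula for $d\sigma(w)$ with $w',w''$ nonempty. In particular
$$\partial\sigma\langle a\rangle=0,\qquad
\partial\sigma\langle a|a'\rangle=\sigma\langle a\rangle\sigma\langle a'\rangle-\sigma\langle\mu(a,a')\rangle. \tag{7}$$

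Call a word *degenerate* if it has length at least two and contains the letter $1$. Let $\mathcal A$ be the quotient by the closed ideal generated by $\sigma\langle1\rangle-1$ and by $\sigma(w)$ for degenerate $w$.

This ideal is $\mathcal B$-stable. Indeed, the cochains in $\mathcal D$ are normalized, so a nonempty word of $\mathcal B$ sends any word containing $1$ to a sum of degenerate words.

It is also $\partial$-stable, hence $d$-stable, because $\mu(1,a)=a=\mu(a,1)$. For an interior letter $1$, the two terms that multiply it with a neighbour cancel. For $w=\langle1|w'\rangle$, the terms without a degenerate factor are $(\sigma\langle1\rangle-1)\sigma(w')$. A final letter $1$ is treated in the same way.

Thus $\mathcal A$ is an algebra in curved $\mathcal B$-modules. If $R=k\oplus\bar R$, it is freely generated by $\theta$ and the $\sigma(w)$ for nonempty words $w$ in a basis of $\bar R$. In particular it is topologically free.

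**Lemma 4.** The map $a\mapsto\sigma\langle a\rangle$ is an algebra isomorphism $R\cong H^\bullet(\mathcal A_0,\partial)$.

*Proof.* Filter by the total number of letters from $\bar R$. The associated graded is the free product of two augmented dg algebras. One is $k\langle\theta\rangle$ with $\partial\theta=\theta^2$, whose cohomology is $k$. The other is the reduced cobar construction of the cofree coalgebra $T^c(\bar R[1])$, whose cohomology is $k\oplus\bar R$ in degree zero. The Künneth formula gives bijectivity, and (7) gives multiplicativity. ∎

### 4.2 The total algebra

Consider $\mathcal A$-bimodules in curved $\mathcal B$-modules. They are exactly the curved modules over the algebra
$$\mathcal U=\mathcal A\otimes\mathcal A^{\mathrm{op}}\otimes\mathcal B.$$
Here the first two factors are embedded by maps $s,t$ with commuting images. The remaining relations, with Koszul signs understood, are
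$$z\,s(a)=s(z_{(1)}a)\,z_{(2)},\qquad z\,t(a)=t(z_{(2)}a)\,z_{(1)}.$$
The operators $d$ on the factors give a derivation of $\mathcal U$ with $d^2=[\omega,\cdot\,]$.

The element $\Theta=s(\theta)-t(\theta)$ satisfies $d\Theta+\Theta^2=0$ and commutes with $\omega$. From now on we use
$$\partial=d+[\Theta,\cdot\,]\ \text{ on }\mathcal U,\qquad \partial=d+\Theta\ \text{ on modules}.$$
Then $\partial^2=[\omega,\cdot\,]$ and $\partial\omega=0$ in $\mathcal U$, and $\partial^2=\omega$ on modules. On $\mathcal A$ this is the previous $\partial$, and $s,t$ commute with $\partial$. On $M\otimes_{\mathcal A}N$ the two middle occurrences of $\theta$ cancel, so $\partial$ obeys the usual tensor product rule.

For $z\in\mathcal B$ put $\bar z=z\langle\,\rangle\in W$. If $z$ is a word whose letters all lie in $C^0$, then $\bar z=f(z)$. For other words with homogeneous letters, $\bar z=0$. Expanding $[\Theta,z]$ for a word $z$ gives
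$$\partial z=dz-\sum_{\substack{z=z'z''\\ z'\ne\emptyset}}s(\sigma\bar z')\,z''
+\sum_{\substack{z=z'z''\\ z''\ne\emptyset}}(-1)^{|z'||z''|}\,t(\sigma\bar z'')\,z', \tag{8}$$
where the sums run over deconcatenations.

The next proposition is the central computation.

**Proposition 5.** The cohomology of $(\mathcal U_0,\partial)$ is concentrated in degree zero. There is an algebra isomorphism $U\cong H^0(\mathcal U_0)$ sending $X\in L$ to the class of $\langle gX\rangle$, and $a\in R$ to the common class of $s(\sigma\langle a\rangle)$ and $t(\sigma\langle a\rangle)$.

*Proof.* Work modulo $\hbar$. Filter $\mathcal U_0$ by word length in $\mathcal B_0$. This filtration is multiplicative, exhaustive and bounded below. By (8), its graded pieces are the tensor products of complexes
$$\mathcal A_0\otimes\mathcal A_0^{\mathrm{op}}\otimes C_0[1]^{\otimes n}. \tag{9}$$
By Proposition 3 and Lemma 4, the first page of the spectral sequence is $\bigoplus_nR\otimes G[1]^{\otimes n}\otimes R$. By (8), its differential is the two-sided bar differential for the projection $G\to R$. The second page is therefore $\operatorname{Tor}^G(R,R)$.

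Since $L$ is projective, the Koszul resolution gives $\operatorname{Tor}^G_n(R,R)\cong S_R^nL$. The monomial $X_1\cdots X_n$ corresponds to the shuffle product of the $\langle X_i\rangle$. These classes have total degree zero. So the spectral sequence degenerates, the cohomology lies in degree zero, and $\operatorname{gr}H^0(\mathcal U_0)=S_RL$.

We now check the relations of $U$. Abbreviate $s(\sigma\langle a\rangle)$ and $t(\sigma\langle a\rangle)$ to $s_a$ and $t_a$.

* By Lemma 4, $a\mapsto s_a$ is a unital algebra map in cohomology.
* By (8), $\partial\langle ga\rangle=t_a-s_a$. It follows from (8) that $\langle m_1c\rangle$ is exact for every $c\in C_0^0$.
* We have $[\langle gX\rangle,s_a]=s_{\rho(X)a}$, and $\langle gX\rangle$ is closed.
* The commutator $[\langle gX\rangle,\langle gY\rangle]$ differs from $\langle g[X,Y]\rangle$ by some $\langle m_1c\rangle$.
* We have $\partial\langle ga|gX\rangle=\langle ga\cdot gX\rangle-s_a\langle gX\rangle$, and $\langle ga\cdot gX\rangle$ differs from $\langle g(aX)\rangle$ by some $\langle m_1c\rangle$.

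We obtain a filtered algebra map $U\to H^0(\mathcal U_0)$. The longest words in (2) form the shuffle product, so the composite
$$S_RL\twoheadrightarrow\operatorname{gr}U\to\operatorname{gr}H^0(\mathcal U_0)$$
is the isomorphism found above. Hence the map is an isomorphism. ∎

## 5. Construction of the quantization

### 5.1 The algebra

There is an $\eta\in\hbar^2\mathcal U^1$ with
$$\omega+\partial\eta+\eta^2=0. \tag{10}$$
Indeed, for any $\eta$ the left side $\omega_\eta$ satisfies $\partial\omega_\eta+[\eta,\omega_\eta]=0$. If $\eta\in\hbar^2\mathcal U^1$, the leading coefficient of $\omega_\eta$ is thus a 2-cocycle of $\mathcal U_0$. It is exact by Proposition 5, so it can be removed by correcting $\eta$ at that order. Start with $\eta=0$, use $\omega\in\hbar^2\mathcal U$, and iterate. If $\varphi=0$, then $\omega=0$ and we take $\eta=0$.

Now $\mathcal E=(\mathcal U,\partial+[\eta,\cdot\,])$ is a dg algebra. Replacing $\partial$ by $\partial+\eta$ identifies curved $\mathcal U$-modules with topologically free dg $\mathcal E$-modules. Define
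$$H=H^0(\mathcal E),\qquad \mathsf h(M)=H^0(M,\partial+\eta).$$
By Lemma 2 and Proposition 5, $H$ is topologically free and $H_0=U$.

### 5.2 The monoidal structure

Let $\mathcal W$ be the category, with closed degree zero morphisms, of curved $\mathcal U$-modules $M$ such that:

* as a left and as a right dg $\mathcal A_0$-module, $M_0$ is graded-free and K-flat (tensoring with it preserves quasi-isomorphisms);
* $H^\bullet(M_0)$ is concentrated in degree zero and is $R$-projective.

It contains $\mathcal A$. It contains the regular module $\mathcal E$ by the filtration (9).

Let $M,N\in\mathcal W$. Lifting an $\mathcal A_0$-basis of $M_0$ shows that $M\otimes_{\mathcal A}N$ is topologically free, with reduction $M_0\otimes_{\mathcal A_0}N_0$. The first condition is preserved by tensor products. The Künneth spectral sequence collapses by projectivity and gives
$$H^\bullet(M_0\otimes_{\mathcal A_0}N_0)=H^0(M_0)\otimes_RH^0(N_0). \tag{11}$$
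This is an isomorphism of $U$-modules, because $\langle gX\rangle$ is primitive.

Thus $\mathcal W$ is monoidal, with unit $\mathcal A$. Let $\Sigma$ be the class of morphisms inverted by $\mathsf h$. By Lemma 2 these are the quasi-isomorphisms modulo $\hbar$. By (11), $\Sigma$ is closed under tensor products. Hence $\mathcal W[\Sigma^{-1}]$ is monoidal.

**Lemma 6.** The functor $\mathsf h$ induces an equivalence $\mathcal W[\Sigma^{-1}]\simeq\mathcal M(H)$.

*Proof.* Put $\mathcal E'=\tau_{\le0}\mathcal E$. By Lemma 2, the dg algebra maps $\mathcal E\leftarrow\mathcal E'\to H$ are quasi-isomorphisms modulo $\hbar$. For a topologically free dg $\mathcal E'$-module $N$, form the completed bar construction
$$\mathsf q(N)=\bigoplus_{n\ge0}\mathcal E\otimes\mathcal E'[1]^{\otimes n}\otimes N.$$
The analogous construction with first factor $\mathcal E'$ maps $\mathcal E'$-linearly to both $N$ and $\mathsf q(N)$. Both maps are quasi-isomorphisms modulo $\hbar$.

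The filtration of $\mathsf q(N)_0$ by $n$ splits as a filtration of graded modules. Its quotients are tensor products of $\mathcal E_0$ with complexes of vector spaces. So $\mathsf q(N)_0$ is graded-free and K-flat on each side.

Therefore $\mathsf q$ defines a $K$-linear functor $\mathcal M(H)\to\mathcal W$ with $\mathsf h\mathsf q\cong\mathrm{id}$. For $M\in\mathcal W$, the natural morphisms
$$M\longleftarrow\mathsf q(\tau_{\le0}M)\longrightarrow\mathsf q(\mathsf hM)$$
lie in $\Sigma$. So $\mathsf q\mathsf h\cong\mathrm{id}$ in the localization. ∎

Transport the monoidal structure along this equivalence:
$$M\boxtimes N=\mathsf h(\mathsf qM\otimes_{\mathcal A}\mathsf qN),\qquad I=\mathsf h(\mathcal A).$$
It is $K$-bilinear, and $\mathsf h$ is strong monoidal. We may therefore identify $\mathsf hM\boxtimes\mathsf hN$ with $\mathsf h(M\otimes_{\mathcal A}N)$, compatibly with all constraints.

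### 5.3 The maps $j$ and the element $e$

The element $1\otimes1\in\mathcal E\otimes_{\mathcal A}\mathcal E$ is a cocycle modulo $\hbar^2$. By Lemma 2 there is a cocycle $J\equiv1\otimes1\pmod{\hbar^2}$. It defines an element of $H\boxtimes H$. Set
$$j(m,n)=(\hat m\boxtimes\hat n)(J),$$
where $\hat m:H\to M$ is $x\mapsto xm$. Similarly, choose a cocycle $e\equiv1\pmod{\hbar^2}$ in $\mathcal A$.

On cocycle representatives, $j(m,n)\equiv m\otimes n\pmod{\hbar^2}$. With (11), this gives (Q1) and (Q3).

To arrange (Q2) we use a counit correction like that of [SS]. By naturality, $j(e,m)=pm$ and $j(m,e)=qm$ for some $p,q\in1+\hbar^2H$. The two unit constraints agree on $I\boxtimes I$, so $pe=qe$. Replace $e$ by $pe$ and $j(m,n)$ by $j(q^{-1}m,p^{-1}n)$. Then (Q2) holds, and $J$ and $e$ are unchanged modulo $\hbar^2$. We have constructed a quasi-quantum groupoid.

If $\varphi=0$, then $\eta=0$, and we take $J=1\otimes1$ and $e=1$. Now $j(m,n)=m\otimes n$ exactly, so $\Psi=0$. By (7) and Lemmas 2 and 4, the map $a\mapsto\sigma\langle a\rangle$ identifies $(R[[\hbar]],\mu)$ with the algebra $I$. The coefficients of $\mu$ are bidifferential operators. To prove parts 1 and 2, it remains to verify (1).

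## 6. The classical limit

Put $\mathcal X^n=\mathcal U_0^{\otimes_{\mathcal A_0}n}$. By (11), its cohomology is $U^{\otimes_Rn}$, in degree zero. The map $\Delta_0(x)=x(1\otimes1)$ is a coassociative chain map $\mathcal X^1\to\mathcal X^2$. It is deconcatenation on $\mathcal B_0$, and it induces the coproduct of $U$. Define chain maps $b:\mathcal X^1\to\mathcal X^2$ and $b:\mathcal X^2\to\mathcal X^3$ by
$$bu=1\otimes u-\Delta_0u+u\otimes1,$$
$$bv=1\otimes v-(\Delta_0\otimes\mathrm{id})v+(\mathrm{id}\otimes\Delta_0)v-v\otimes1.$$
Then $b^2=0$, and $b$ kills one-letter words. On cohomology, $\operatorname{Alt}\circ\, b=0$ by cocommutativity of $U$.

**Lemma 7.** Let $c\in C_0^n$ be a cocycle representing $\chi\in\Lambda_R^nL$.

(a) If $n=2$ and $\partial u=\langle c\rangle$, then the class of $bu$ has alternation $\chi$.

(b) If $n=3$, $\partial u=\langle c\rangle$ and $\partial v=bu$, then the class of $bv$ has alternation $-\chi$.

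*Proof.* By (8), $\partial=d$ on words whose letters have positive degree in $C_0$. The elements $u,v$ exist because the $\mathcal X^i$ have no cohomology in positive degrees. The elements $bu$ in (a) and $bv$ in (b) are cocycles.

The answer does not depend on the choices. Changing the last chosen element by a cocycle has no effect, since $\operatorname{Alt}\circ\, b=0$. In (b), any change of $u$ has the form $\partial u'$, and we can compensate by adding $bu'$ to $v$. If $c$ changes by $m_1c'$, we can add $\langle c'\rangle$ to $u$, which leaves $bu$ unchanged.

So the answer is an additive function of $\chi$, and we may assume $\chi$ decomposable. Let $x,y,z$ be the images under $g$ of $X,Y,Z\in L$.

For $c=xy$, take $u=-\langle x|y\rangle$. Then $bu=\langle x\rangle\otimes\langle y\rangle$, which proves (a).

For $c=(xy)z$, take $u=\langle xy|z\rangle$. Then $bu=-\langle xy\rangle\otimes\langle z\rangle$, so we may take $v=\langle x|y\rangle\otimes\langle z\rangle$. Now $bv=-\langle x\rangle\otimes\langle y\rangle\otimes\langle z\rangle$, which proves (b). ∎

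For the first two formulas of (1), Lemma 2 lets us compute modulo $\hbar^2$, where $\eta=0$ and $J=1\otimes1$.

**Functions.** For $a\in R$, take the lift $\tilde a=\sigma\langle fg(a)\rangle$. By (4) and (8),
$$\partial\langle ga\rangle\equiv\hbar\langle g\delta a\rangle-s(\tilde a)+t(\tilde a).$$
Modulo $\hbar^2$, the maps $\alpha,\beta$ are induced by $s,t$. This proves the first formula.

**Sections.** For $X\in L$, choose $u\in\mathcal U^0$ with $\partial u\equiv\langle g\delta X\rangle\pmod\hbar$. By (4), $\tilde X=\langle gX\rangle-\hbar u$ is a cocycle modulo $\hbar^2$ lifting $X$. Since $\langle gX\rangle$ is primitive,
$$\tilde X(1\otimes1)-\tilde X\otimes1-1\otimes\tilde X\equiv\hbar\,bu .$$
Lemma 7(a) proves the second formula.

**The trivector.** Write $\eta\equiv\hbar^2\eta_2$ and $J\equiv1\otimes1+\hbar^2J_2$ modulo $\hbar^3$. By (4) and (10),
$$\partial\eta_2=\langle g\varphi\rangle\quad\text{in }\mathcal X^1.$$
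In the regular module $\mathcal E$, the element $1$ is killed by $\partial+\eta$, so the curved module operator $\partial$ sends it to $-\eta$. Hence
$$(\partial+\eta)(1\otimes1)=\eta(1\otimes1)-\eta\otimes1-1\otimes\eta\equiv-\hbar^2\,b\eta_2\pmod{\hbar^3}.$$
Since $J$ is a cocycle, $\partial J_2=b\eta_2$. The definition of $j$ gives
$$\Psi\equiv\hbar^2\big(J_2\otimes1+(\Delta_0\otimes\mathrm{id})J_2-1\otimes J_2-(\mathrm{id}\otimes\Delta_0)J_2\big)=-\hbar^2\,bJ_2\pmod{\hbar^3}.$$
By Lemma 7(b), $\operatorname{Alt}(\Psi/\hbar^2)\equiv\varphi$.

This proves parts 1 and 2 of the Theorem. The Corollary follows by Proposition 1(a).

## 7. Twists

The algebra $\tilde G$ for the twist by $\lambda$ is the same algebra as before, with generator $\xi'=\xi-\lambda$. The map $\tilde\rho$ is unchanged, since $\pi'=\pi-\rho\lambda$. So $P$ and $f$ are unchanged, and
$$g'(y)=g(e^{-\hbar\lambda}y),\qquad
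\gamma'-\gamma=g(e^{-\hbar\lambda}-1).$$
Thus $g$ and $g'$ have the same image, and this image contains $\gamma'-\gamma$. The two twisted actions differ by braces with $\gamma'-\gamma$. Hence $C'=C$ and $\mathcal B'=\mathcal B$, with
$$d'=d+[\zeta,\cdot\,],\qquad \zeta=\langle\gamma'-\gamma\rangle\equiv-\hbar\langle g\lambda\rangle\pmod{\hbar^2}.$$

Since $\zeta$ is primitive, replacing $d$ by $d+\zeta$ is a monoidal isomorphism between the two categories of curved modules. It takes $W$ to $W'$, and therefore $\mathcal A$ to $\mathcal A'$. It is the identity modulo $\hbar$, so it identifies $\mathcal W$ with $\mathcal W'$ as monoidal categories. Under this identification, $\mathsf h'(M)=H^0(M,\partial+\zeta+\eta')$.

The operator
$$x\mapsto\partial x+(\zeta+\eta')x-(-1)^{|x|}x\eta$$
on $\mathcal U$ squares to zero, because both $\eta$ and $\zeta+\eta'$ solve (10). By Lemma 2 it has a cocycle $u=1+\hbar u_1+\cdots$.

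Conjugation by $u$ gives an algebra isomorphism $H\cong H'$ that is the identity modulo $\hbar$. Multiplication by $u$ gives a compatible natural isomorphism $\mathsf h\cong\mathsf h'$. Both functors induce monoidal equivalences from $\mathcal W[\Sigma^{-1}]$, so we obtain the required monoidal equivalence.

Transported along it, $j'$ becomes $(m,n)\mapsto u^{-1}j'(um,un)$. Its value at $(1,1)$ is
$$u^{-1}(u\otimes u)\equiv1\otimes1+\hbar\,bu_1\pmod{\hbar^2}.$$
The cocycle equation for $u$ gives $\partial u_1=\langle g\lambda\rangle$ modulo $\hbar$. By Lemma 7(a), the class of $bu_1$ has alternation $\lambda$. This proves part 3. ∎

**Remark.** The construction depends on the choices of $\kappa$ and $F$. Through (F2) it uses that the base is finite-dimensional. We make no claim about formulas that are universal in the graph-theoretic sense of [Mo].
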